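# Relaxations, fragile matroids and irrelevant vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a matroid and a circuit-hyperplane relaxation of it are representable over fixed finite fields, then both have bounded path-width. The same method bounds the path-width of fragile matroids over any finite field. This proves the Bounded Canopy Conjecture and hence Rota's Conjecture for GF(5). It also proves the irrelevant vertex conjecture for vertex-minors. No structure theorem or grid theorem is used.

## 1. Results

The *path-width* of a matroid is the least $w$ for which the ground set $E$ can be ordered so that every initial segment $S$ has $r(S)+r(E-S)-r(E)\le w$. The *linear rank-width* of a graph is defined in the same way, using the binary rank of the adjacency matrix between $S$ and its complement. Bounding these parameters is strictly stronger than bounding branch-width and rank-width.

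**Theorem 1.** For all finite fields $F,F'$ there is $w$ with the following property. If $M$ is $F$-representable, $M'$ is $F'$-representable, and $M'$ is obtained from $M$ by relaxing a circuit-hyperplane, then $M$ and $M'$ have path-width at most $w$.

**Theorem 2.** For every finite field $F$ and integer $k$ there is $w$ with the following property. If $N$ is a $k$-element minor of an $F$-representable matroid $M$ of path-width more than $w$, then $N$ is a minor of both $M\backslash e$ and $M/e$ for some $e\notin E(N)$.

Theorem 2 implies the Bounded Canopy Conjecture, which is the same statement with branch-width and with minors taken up to isomorphism. Mayhew, Whittle and van Zwam [12] proved that this conjecture implies the following.

**Corollary 3.** There are only finitely many excluded minors for GF(5)-representability.

For a graph $G$, let $G*v$ denote local complementation at $v$. Let $G/v$ be obtained by pivoting on an edge at $v$, if there is one, and deleting $v$.

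**Theorem 4.** For every $k\ge1$ there is $w$ with the following property. If $H$ is a $k$-vertex vertex-minor of a graph $G$ of linear rank-width more than $w$, then for some $v\notin V(H)$, $H$ is a vertex-minor of all three of $G-v$, $G*v-v$ and $G/v$.

**Previous results.** Relaxations within the binary and ternary matroids were described by Lucas, Truemper, and Oxley and Whittle (see [4]). Clark, Oxley and van Zwam [4] proved Theorem 1 for $F=F'=\mathrm{GF}(4)$. Rota's Conjecture has published proofs for fields of order at most four [6].

The branch-width forms of Theorem 2 and of Theorem 1 with $F=F'$ are Conjectures 1.2 and 1.3 in Geelen and Hoersch [9], who showed that the second implies the first. The first goes back to [7]. Geelen, Gerards and Whittle reported proofs of both as part of their announced solution of Rota's Conjecture [8]. To my knowledge those proofs have not appeared. Theorems 1 and 2 are stronger than the reported statements, since they bound path-width and Theorem 1 allows two different fields.

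The rank-width form of Theorem 4 is Conjecture 5 of Barabash, Geelen, McCarty, McFarland and Wollan [2], who proved a version for $k$-apex circle graphs. It is the vertex-minor analogue of the Unique Linkage Theorem [13].

Our proofs use compactness and give no explicit bounds. We do not prove Rota's Conjecture for larger fields.

**Method.** All three theorems follow from one zero-sum theorem for matrices. A limit of counterexamples turns out to be built from finitely many linear orders. The limit points of these orders form a compact graph containing an infinite path. Along that path we construct a zero sum, either by simulating crossings or by a planar argument.

The matrix formulation is close to that of [9]. Lemma 7 uses blocking sequences, as in [6]. Related half-graph structures occur in [1, 5]. The division into a crossing case and a planar case follows the spirit of graph minor theory, and Section 4 is modelled on foliations. Besides Higman's lemma [10] and the reduction in [12], we use results from [3] and [11], stated where needed.

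## 2. A zero-sum theorem

Throughout, $R$ is a finite product of finite fields. A matrix over $R$ is *coherent* if every finite square submatrix has determinant zero or a unit. Equivalently, every finite submatrix has the same rank in all factors of $R$.

A *system* consists of a set $V$, a symmetric coherent $V\times V$ matrix $A$, and vectors $b,u\in R^V$. A finite nonempty set $Y\subseteq V$ is *null* if $A[Y,Y]x=b_Y$ has a solution and all its solutions satisfy $u_Y\cdot x=0$. Equivalently, there are $x,y$ with
$$A[Y,Y]x=b_Y,\qquad A[Y,Y]y=u_Y,\qquad u_Y\cdot x=0.\tag{1}$$
Since $u_Y\cdot x=b_Y\cdot y$, this is symmetric in $b$ and $u$. A system is *tight* if it has no null set.

- A system is *bipartite* if $V$ is divided into *rows* and *columns*, $A$ vanishes between elements of the same kind, $b$ vanishes on rows, and $u$ vanishes on columns.
- A system is *binary* if $R$ is a power of GF(2) and $A$ has entries $0,1$. A binary system is *strongly tight* if no set $Y$ is null after adding $1$ to the diagonal entries indexed by a proper, possibly empty, subset of $Y$.

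Put $\rho(S,T)=\operatorname{rank}A[S,T]$. The *width* of a finite system is the least $w$ such that, in some ordering, $\rho(S,V-S)\le w$ for all initial segments $S$. For a bipartite system with row-column block $C$, this is the path-width of the matroid of $[I\,|\,C]$. For a binary system it is the linear rank-width of the underlying graph.

**Theorem 5.** For fixed $R$, the finite tight bipartite systems and the finite strongly tight binary systems have bounded width.

In the following deductions we use that removing $k$ elements changes these widths by at most $k$.

*Proof of Theorem 1.* Let $X$ be the circuit-hyperplane. It is the only set with different ranks in $M$ and $M'$. Choose $e\in X$ and $f\notin X$. Representing both matroids with respect to the basis $(X-e)\cup f$ gives a matrix
$$\begin{pmatrix}C&u\\ b&d\end{pmatrix}$$
over $R=F\times F'$, with last row $f$ and last column $e$. Here $C$ is coherent and $d=(0,d')$ with $d'\ne0$.

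Consider the bipartite system defined by $C,b,u$. If rows $I$ and columns $J$ form a null set, then the submatrix on $(I\cup f)\times(J\cup e)$ has rank $\operatorname{rank}C[I,J]$ over $F$, and rank one greater over $F'$. So $(X-I)\cup J$ has different ranks in $M$ and $M'$, a contradiction. The system is therefore tight, and Theorem 5 applies. ∎

*Proof of Theorem 2.* Choose a reduced representation $\begin{pmatrix}C&P\\Q&D\end{pmatrix}$ of $M$ in which $D$ represents $N$. Let $R$ have one factor $F$ for each pair consisting of a row of $Q$ or zero, and a column of $P$ or zero. In that factor, use the matrix $C$ and let $(b,u)$ be that pair.

If $M$ has large path-width, this system has a null set with rows $I$ and columns $J$. Restrict $C$ to $I\times J$. Row and column operations then clear $P$ and $Q$ without changing $D$. Thus we still obtain $N$ if we delete $I$ and contract $J$ instead of the reverse. Any $e\in I\cup J$ will do. ∎

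*Proof of Theorem 4.* We use Bouchet's description of vertex-minors [3]. Identify $G$ with its adjacency matrix and put $L(G)=\{(x,Gx)\}\subseteq(\mathrm{GF}(2)^2)^{V(G)}$. Let $T=V(H)$, and choose a nonzero $z_v\in\mathrm{GF}(2)^2$ for each $v\notin T$. Keep the vectors of $L(G)$ whose coordinate at each such $v$ is $0$ or $z_v$, and restrict them to $T$. The resulting space has dimension $|T|$. If it is $L(H)$, then $H$ is a vertex-minor of $G-v$, $G*v-v$ or $G/v$, according as $z_v$ is $(0,1)$, $(1,1)$ or $(1,0)$. Local complementation of $G$ permutes these three graphs up to local equivalence.

We may thus assume $G[T]=H$. Suppose that each $v\notin T$ has a reduction that loses $H$, necessarily corresponding to some $(1,d_v)$. Let $A$ be the adjacency matrix of $G-T$ with diagonal $(d_v)$. Take $R=\mathrm{GF}(2)^{T\times T}$, and in factor $(s,t)$ let $u,b$ be the neighbourhood vectors of $s,t$.

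Suppose $Y$ is null when its diagonal is changed to $(d'_v)$. Put $z_v=(1,d'_v)$ on $Y$ and $z_v=(0,1)$ elsewhere. For $t\in T$, take a solution with right side $G[Y,t]$ and add the unit vector at $t$, obtaining $x$. Then $(x,Gx)$ is kept, and restricts to the generator of $L(H)$ at $t$. So the resulting space is $L(H)$, and $d'_v\ne d_v$ for every $v\in Y$. The system is strongly tight, and Theorem 5 applies. ∎

The rest of the paper proves Theorem 5.

## 3. Passing to an infinite system

A sequence of $m$-tuples $a^1,\dots,a^n$ from $V$ is *homogeneous* if $b(a^s_i)$ and $u(a^s_i)$ do not depend on $s$, and there are matrices $D,U$ with
$$A(a^s_i,a^s_j)=D_{ij},\qquad A(a^s_i,a^t_j)=U_{ij}\quad(s<t).$$
Elements may repeat. Loops count as directed cycles below.

**Lemma 6.** For a homogeneous sequence in a tight system, long enough in terms of $m$ and $R$, the digraph with arcs $i\to j$ for $D_{ij}\ne U_{ij}$ is acyclic.

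*Proof.* Otherwise restrict the tuples to a shortest directed cycle. Then $D-U$ has exactly one nonzero entry in each row and column. These entries are units, because $A$ contains the coherent matrix $\begin{pmatrix}U_{ij}&U_{ij}\\D_{ij}&U_{ij}\end{pmatrix}$. So
$$(D-U)X_s=(D-U)^{\mathsf T}X_{s-1}+b$$
defines a permutation $X_{s-1}\mapsto X_s$ of a finite set, as does the same rule with $u$ for $b$. Take $n$ divisible by both orders and start at $X_0=0$, so that $X_n=0$. The vectors $x_s=X_s-X_{s-1}$ satisfy
$$\sum_{t<s}U^{\mathsf T}x_t+Dx_s+\sum_{t>s}Ux_t=b,\qquad\sum_sx_s=0.$$
Obtain $y$ from $u$ in the same way. Adding the coordinates of repeated elements gives (1), a contradiction. ∎

**Lemma 7.** A finite tight bipartite or binary system of width more than $w$ has a subsystem of width more than $w$ whose size is bounded in terms of $w$ and $R$.

*Proof.* Call disjoint sets $S,T$ *inseparable* if $\rho(X,V-X)>w$ whenever $S\subseteq X\subseteq V-T$.

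By [11], a matroid over a fixed finite field with path-width more than $w$ has a minor of bounded size with path-width more than $w$. The same holds for vertex-minors and linear rank-width. Taking minors does not increase the connectivity function. So there is a bounded set $W$ such that every ordering of $W$ has an initial segment inseparable from the rest of $W$.

It suffices to show that an inseparable pair $S,T$ remains inseparable in a subsystem with boundedly many further elements. We use downward induction on $k=\rho(S,T)$, the case $k>w$ being trivial. Choose an invertible $k\times k$ submatrix $A[S_0,T_0]$ of $A[S,T]$, and put
$$\hat A(v,v')=A[v,T_0]\,A[S_0,T_0]^{-1}A[S_0,v'].$$
Draw an arc $v\to v'$ when $A(v,v')\ne\hat A(v,v')$. A set $X$ between $S$ and $V-T$ has $\rho(X,V-X)=k$ exactly when no arc leaves it. Hence there is a directed path from $S$ to $T$. Take a shortest one, $v_0,\dots,v_\ell$.

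Colour $v$ by $A[v,S_0\cup T_0]$, so that $\hat A$ depends only on colours. For some bounded $m$, every $m$-vertex subpath contains identically coloured pairs $(v_i,v_{i+1})$ and $(v_j,v_{j+1})$ with $i<j$. If $\hat A(v_i,v_{i+1})=\hat A(v_{i+1},v_i)$, then $v_{i+1}\to v_i$. Otherwise $v_i\not\to v_{j+1}$ forces $v_{j+1}\to v_i$. Thus every such subpath spans a directed cycle.

If $\ell$ were large, we could choose many separated $m$-vertex subpaths with the same colours, internal entries, and values of $b,u$. There are no forward arcs between them, so they form a homogeneous sequence with $U=\hat A$. This contradicts Lemma 6, so $\ell$ is bounded.

Each way of distributing the interior of the path between $S$ and $T$ gives an inseparable pair with $\rho>k$. Apply induction to all these pairs. ∎

Suppose Theorem 5 fails. For each $n$ take a counterexample of width more than $n$, all of the same kind. List its elements beginning with subsystems from Lemma 7 for $w=1,2,\dots,n$. Along a subsequence, the data on the first $j$ elements stabilise for every $j$.

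**From now on, $V$ is the resulting infinite system.** It is tight and bipartite, or strongly tight, and its finite subsystems have unbounded width.

## 4. The graph of germs

For filters $p,r$ on $V$ put
$$U(p,r)=\lim_{a\to p}\ \lim_{c\to r}A(a,c),$$
regarding elements as principal filters. We use only filters for which these inner and outer limits, and the limits of $b$ and $u$, exist. Ultrafilters qualify.

**Lemma 8.** For such filters $p_1,\dots,p_m$, not necessarily distinct, there are sets $N_i\in p_i$ with the following property. For all $a_i\in N_i$, the digraph with arcs $i\to j$ for $A(a_i,a_j)\ne U(p_i,p_j)$ is acyclic.

*Proof.* Otherwise choose offending tuples $a^1,a^2,\dots$ successively. We may require that $b,u$ take their limiting values, that $U(a^s_i,p_j)=U(p_i,p_j)$, and that $A(a^s_i,a^t_j)=U(p_i,p_j)$ for $s<t$. An infinite subsequence is homogeneous, contrary to Lemma 6. ∎

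**Lemma 9.** $V$ has a finite partition into linearly ordered *parts* such that each function $A(c,\cdot)$ changes value at most once on each part.

*Proof.* Fix an ultrafilter $p$ and put $S_c=\{a:A(c,a)\ne U(c,p)\}$. For ultrafilters $r,r'$, apply Lemma 8 to $(p,p,r,r')$, obtaining $P\in p$, $Q\in r$ and $Q'\in r'$. Shrink $Q,Q'$ so that $U(\cdot,p)$ is constant on each.

Let $c\in Q$ and $a\in S_c\cap P$. Then $c\to a$, so $a\not\to c$, and $A(a,c)=U(p,r)\ne U(r,p)$. Hence $A(c,\cdot)$ is constant on $S_c\cap P$, and $a'\to c$ for every $a'\in P-S_c$. The same holds for $c'\in Q'$. So $S_c\cap P$ and $S_{c'}\cap P$ are comparable by inclusion, since otherwise there is a cycle $c\to a\to c'\to a'\to c$.

The space of ultrafilters is compact, so finitely many sets $Q\times Q'$ cover $V^2$. Intersect the corresponding sets $P$. On this member of $p$ the sets $S_c$ form a chain, and we order it so that they are initial segments. Finitely many such ordered sets cover $V$. Make them disjoint. ∎

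In the bipartite case we also separate rows from columns.

For a linearly ordered set, consider the Stone space of the Boolean algebra generated by its convex subsets. Its points are the elements and the *germs*. A germ *approached from below* is given by a nonempty initial segment with no last element. It is generated by the nonempty final segments of that segment, which we call its *tails*. Germs *approached from above* are defined symmetrically.

Let $\Omega$ be the disjoint union of these spaces for the parts. It is compact and Hausdorff. A pointwise limit of functions with at most one change has at most one change. So $U$ is defined on $\Omega^2$, and Lemma 8 applies to points of $\Omega$. Put
$$B(p,r)=U(p,r)-U(r,p),$$
and let $\Gamma$ be the graph on $\Omega$ with $p\sim r$ when $B(p,r)\ne0$. Elements of $V$ are isolated in $\Gamma$. We record four facts.

**(a)** *We have $p\not\sim r$ if and only if $A$ is constant on a product of neighbourhoods of $p$ and $r$. Hence adjacency is a closed relation.* Indeed, if $U(p,r)=U(r,p)$, any other value gives a 2-cycle in Lemma 8.

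**(b)** *$\Gamma$ has bounded degree.* If $p\sim r$ and $T$ is a tail of $r$, then $A(a,\cdot)$ is nonconstant on $T$ for all $a$ near $p$. So $p$ has at most one neighbour in each part.

**(c)** *Every word $p_1\cdots p_n$ of germs can be realised by distinct elements $a_i$, arbitrarily near $p_i$, with $A(a_i,a_j)=U(p_i,p_j)$ for $i\le j$.* Choose the elements successively, using (a) for the diagonal.

**(d)** *$B$ is coherent.* For finite lists $P,Q$ of germs, realise $(PQ)^n$ and take the submatrix between the copies of $P$ and of $Q$. Subtracting consecutive block rows shows that its rank in each factor is $n\operatorname{rank}B[P,Q]+O(1)$.

Let $\Lambda$ be a finite connected set of at least two vertices of $\Gamma$. A *chart* for $\Lambda$ is a union $N$ of disjoint tails $N_p$ ($p\in\Lambda$), with a linear order $\prec$, such that:

- on $N_p$, the order is the original one directed towards $p$, and $b,u$ are constant;
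- $A(a,c)=U(p,r)$ whenever $a\in N_p$, $c\in N_r$ and $a\preceq c$.

A germ in the closure of $N_p$ *lies over* $p$. It determines a germ of $(N,\prec)$, its *position*.

**Lemma 10.**

1. Charts exist. The nonempty final segments of a chart are charts, and their closures form a neighbourhood basis of $\Lambda$.
2. Let germs $s,t$ lie over $p,r$. Then $U(s,t)=U(p,r)$ if $s$ precedes $t$, or if they share a position approached from below. Otherwise $U(s,t)=U(r,p)$.
3. We have $s\sim t$ exactly when $p\sim r$ and the positions agree. We have $s=t$ exactly when $p=r$ and the positions agree.

*Proof.* Choose disjoint tails on which $b$, $u$ and all $U(\cdot,p)$ with $p\in\Lambda$ are constant, and which satisfy Lemma 8 for all tuples from $\Lambda$ of length at most $\max(4,|\Lambda|)$.

For $a\in N_p$ and $c\in N_r$, draw $a\to c$ if $A(a,c)\ne U(p,r)$. There is exactly one arc between $a$ and $c$ if $p\sim r$, and none otherwise. A shortest directed cycle is chordless, so it has length four or meets each tail at most once. Hence the digraph is acyclic.

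Suppose $a\to c$ and $a'\in N_p$ is closer to $p$ than $a$. Then $A(c,a)=U(c,p)$, so $A(c,a')$ has the same value by Lemma 9, and $a'\to c$. We may therefore add an arc $a'\to a$ whenever $a'$ is closer to $p$ than $a$, without creating a cycle. Order $N$ so that all arcs point backwards. This is a chart.

If $p\sim r$, every element of $N_r$ precedes a tail of $p$. By connectivity, every element precedes a tail of every $p\in\Lambda$. This proves the first assertion. The others follow from the definitions, since every convex subset of $N_p$ is the trace of a convex subset of $N$. ∎

In particular, $\Lambda$ itself occupies the last position, which is approached from below.

**Lemma 11.** The two-way infinite induced paths of $\Gamma$ form a nonempty closed subset of $\Omega^{\mathbb Z}$.

*Proof.* If two clopen sets have no edge between them, the corresponding submatrix of $A$ has finitely many distinct rows, by (a) and compactness.

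Suppose all components of $\Gamma$ are finite. Take a chart $N$ for a nontrivial component. Since adjacency is closed, the closure of some final segment $N'$ has no neighbour outside the closure of $N$. For initial segments $S$ of $N'$,
$$\rho(S,V-S)\le\rho(N',V-N)+\rho(S,N-S),$$
and the right side is bounded. An isolated vertex similarly has a neighbourhood $N'$ with $\rho(N',V)$ finite, which we order arbitrarily.

Finitely many of these ordered sets cover $V$. List them one after another, omitting repeated elements. Cut-rank is subadditive under unions, so this ordering has bounded width, a contradiction.

By (b), $\Gamma$ therefore has arbitrarily long induced paths. A limit of induced paths of a fixed length is a walk. Lemma 10(3), applied to a chart for its vertices, shows that it is again an induced path. Compactness finishes the proof. ∎

## 5. Words, and the binary case

Realise a word $p_1\cdots p_n$ as in (c), with $b,u$ taking their limiting values. Give the letters variables $x_1,\dots,x_n$. The *residual* of a germ $r$ at time $t$ is
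$$\xi_t(r)=\sum_{i\le t}x_iU(p_i,r)+\sum_{i>t}x_iU(r,p_i)-b(r).$$
Thus the $t$-th letter adds $x_tB(p_t,\cdot)$ to the residual, and its equation in $Ax=b$ is $\xi_t(p_t)=0$.

The *total* of a germ is the sum of the variables of its occurrences. Both $\xi_0$ and $u\cdot x$ depend only on the totals. To contradict tightness we need a nonempty word whose equations have a solution and force $u\cdot x=0$.

*Proof of Theorem 5 in the binary case.* By Lemma 11 and the pigeonhole principle, there is an induced path $p_1,\dots,p_m$ with $\sum b(p_i)=\sum u(p_i)=0$. Take the word
$$p_m\cdots p_2\,p_1\,p_2\cdots p_m,$$
and add $1$ to the diagonal at every letter except $p_1$. The equation of a modified letter says that its variable equals its current residual.

The first occurrence of $p_j$, for $j\ge2$, therefore has variable $\sum_{i\ge j}\xi_0(p_i)$. The middle letter demands $\sum_i\xi_0(p_i)=0$. The variables of the two occurrences of $p_j$ differ by the total of $p_{j-1}$. So all totals are equal, and $u\cdot x=0$.

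With all totals zero we have $\xi_0=b$, and the middle demand holds, so there is a solution. This contradicts strong tightness. ∎

From now on the system is bipartite. Column variables occur only in the homogeneous equations of row letters and do not affect $u\cdot x$, so we ignore them and those equations. Row letters change the residual, and column letters test it.

## 6. Crossings

By Lemma 11 and Zorn's lemma, there is a minimal nonempty closed shift-invariant set $\mathcal Z$ of two-way infinite induced paths. Let $K$ be the closed set of their vertices. By minimality, each member of $\mathcal Z$ has arbitrarily large shifts, in both directions, in any nonempty open subset of $\mathcal Z$.

A *line* is a two-way infinite induced path in $\Gamma[K]$ obtained from a member of $\mathcal Z$ by replacing a finite subpath. Both ends of a line visit every nonempty open subset of $K$ infinitely often.

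Write a line as $\dots,v_0,c_0,v_1,c_1,\dots$, with rows $v_i$ and columns $c_i$. Choose units $\lambda_i,\kappa_i$ with
$$\lambda_i\kappa_iB(v_i,c_i)=-1,\qquad\lambda_{i+1}\kappa_iB(v_{i+1},c_i)=1.$$
We consider three configurations of vertices of $K$ off the line.

- An *apex row* is a row $z$ with $\sum_i\kappa_iB(z,c_i)\ne0$.
- An *apex column* is a column $z$ with $\sum_i\lambda_iB(v_i,z)\ne0$.
- A *fork* is a column $z$ with exactly one neighbour on the line, together with a row $v^*\sim z$ that has no neighbour on the line.

Each of the two sums is a unit multiple of the determinant of a row-column block of $B$, on $z$ and a finite subpath. So it is a unit when nonzero.

**Proposition 12.** No line has a fork. It is also impossible that some line has an apex row and some line has an apex column.

### Words as programs

Consider a word in the letters of a line. Call the indices $i$ *strands*, and give them time-dependent *potentials* $X_i$ satisfying
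$$X_{i+1}-X_i=\kappa_i\,\xi(c_i).$$
The initial potentials are determined up to a common additive constant. Afterwards, a letter $v_i$ with variable $x$ adds $x/\lambda_i$ to $X_i$. Thus:

- $v_i$ overwrites $X_i$ with an arbitrary value;
- $c_i$ demands $X_i=X_{i+1}$.

The total of $v_i$ is $\lambda_i$ times the net change in $X_i$. A solution of the word is a run obeying these rules whose initial potentials are those computed from its own totals.

We can copy a value to an adjacent strand by overwriting and then demanding equality. Regard some strands as holding *registers* and the others as *vacant*. Registers can move through vacant strands, keeping their order. So a word can carry out any program on an ordered list of registers built from these instructions:

- create a register with an arbitrary value;
- discard a register;
- demand that two adjacent registers be equal.

It needs only as many strands as the greatest length of the list.

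### Proof of Proposition 12

Suppose that a line $\gamma$ has a fork, or that $\gamma$ has an apex row and a line $\delta$ has an apex column.

**Step 1: exchanging registers.** Assume for now that there are enough vacant strands to move the list freely past the fork or apex row.

A fork attached at $v_0$ provides an extra strand. Define its potential by $\xi(z)=\lambda_0B(v_0,z)(X_0-X^*)$. Then $v^*$ overwrites $X^*$, and $z$ demands $X^*=X_0$. Save the initial value of $X^*$ at the left end of the list, and restore it at the end. In between, we can exchange adjacent registers by parking one on the extra strand.

For an apex row $z$, use the convention that the letter $z$ leaves the potentials far to the right unchanged. If the strands between its extreme neighbours are vacant, it adds an arbitrary common constant to all registers on its left.

Suppose also that we can create *ground* registers, all holding one value $g$. We can then add an arbitrary constant to any interval of registers, as follows. Put a ground register just before the interval. Use $z$ just after the interval, and then between that register and the interval. Finally demand that the register equal a new ground register. The two variables of $z$ then sum to zero, and everything outside the interval is restored.

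Measure values from $g$. Copy adjacent registers $X,Y$ to get $X,X,Y,Y$, add an arbitrary constant to the middle two, and demand that one of them equal ground. This inserts $Y-X$ or $X-Y$, as we choose, between $X$ and $Y$. Subtraction from ground gives negation, so we can insert sums as well. The usual crossover
$$(X,Y)\to(X,\,X-Y,\,Y)\to(X,\,Y,\,X-Y,\,X,\,Y)\to(Y,X)$$
now exchanges the two registers.

Ground registers can be prepared in advance. To insert one before the last $d$ registers, suppose a block
$$(y_1,\dots,y_d,\ g,\ y_d,\dots,y_1)$$
with arbitrary $y_i$ lies just to the right of the list. Equate the last register with $y_1$ and discard both, then do the same with $y_2$, and so on. This has the desired effect. A program therefore needs only a finite sequence of these blocks with a common $g$, placed on its right. We call this its *supply*. The letter $z$ never changes the unused supply.

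**Step 2: two tests.** Let $\bar X$ be potentials on $\gamma$ for the residual $-b$. Far to the right, where $\gamma$ follows a member of $\mathcal Z$, choose $i<j$ with $\bar X_i=\bar X_j$. Take a chart for $v_i,c_i,\dots,v_j$. For some $h>0$, the translate of this subpath by $h$ lies over it, vertex by vertex.

By Lemma 10, the translate has a single position, which is not the last. Its values of $B$ agree with those of the original up to a common sign. So $\kappa_{l+h}/\kappa_l$ is constant for $i\le l<j$. The demands $X_i=X_j$ and $X_{i+h}=X_{j+h}$ therefore say
$$\sum_{l=i}^{j-1}\kappa_l\,\xi(c_l)=0,\qquad\sum_{l=i}^{j-1}\kappa_l\,\xi(c_{l+h})=0.\tag{2}$$
Both hold for $\xi=-b$.

Let $J$ be the closure of a tail of $v_i$ lying after the position of the translate. For $v\in J$, Lemma 10 gives $U(v,c_l)=U(v_i,c_l)$ and $U(v,c_{l+h})=U(c_l,v_i)$. Thus
$$\zeta=\sum_l\kappa_lU(v,c_l),\qquad\zeta'=\sum_l\kappa_lU(v,c_{l+h})$$
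are constant on $J$, and $\zeta-\zeta'=\kappa_iB(v_i,c_i)$ is a unit. Also $u$ is constant on $J$.

Choose an interval $I$ of strands containing $i,\dots,j+h$ and spanning the attachments of the fork or apex row. By Step 1 there is a program $\Pi$ on the registers of $I$ that makes the two demands and leaves these registers unchanged.

Let $W^-$ and $W$ be long intervals immediately to the left and right of $I$. Call their strands with rows in $J$ *holes*. We can have as many holes as we wish. Rows of $W^-\cup W$ are not adjacent to the columns in (2).

**Step 3: the fork.** Use the following word. Discard the registers at the holes, and move the other registers of $W^-\cup W$ away from $I$. Run $\Pi$ in the space obtained. Move the registers back and overwrite the holes.

In any solution, all totals vanish except at holes. If $\sigma$ is their sum, then (2), applied to $\xi_0$, gives $\zeta\sigma=\zeta'\sigma=0$. Hence $\sigma=0$ and $u\cdot x=0$. There is a solution: start from $\bar X$ and restore the holes to their initial values. This contradicts tightness.

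**Step 4: the two apexes.** We use a word $\mathbf w_1\mathbf w_2$, in which $\mathbf w_1$ prepares the supply on $\delta$ and $\mathbf w_2$ runs $\Pi$ on $\gamma$. Totals are taken separately in the two words.

Let $W_0\subseteq W$ be the interval vacated by discarding the holes and pushing the other registers to the right. Take $W$ long enough that $W_0$ has room to run $\Pi$, and can hold the supply with one strand to spare for each factor of $R$.

Take a chart $N$ for the set $\Lambda$ consisting of the apex row and the part of $\gamma$ on $W^-\cup I\cup W$. Since $J\cap K$ is infinite, it contains a point with no neighbour in $\Lambda$. By (a), we can choose a clopen neighbourhood $J'\subseteq J$ of that point and shrink $N$ so that $A$ is constant between $J'$ and each $N_c$. We also arrange that all points over holes lie in $J$.

By minimality of $\mathcal Z$, the line $\delta$ has a subpath $\tilde W$, with vertices $\tilde v_m,\tilde c_m$, lying over the part of $\gamma$ on $W$. Realise $\mathbf w_1\mathbf w_2$ as in (c), with one change: if the position of $\tilde W$ is approached from above, choose the elements for $\mathbf w_1$ in reverse order. This transposes $U$ within $\mathbf w_1$, so the description by programs applies there with $-B$ for $B$.

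By Lemma 10 and the choice of $J'$, in either case letters of $\tilde W$ have the same entries as the corresponding letters of $W$ would have:

- with one another;
- with the letters of $\mathbf w_2$;
- with rows in $J'$.

Their values of $b,u$ also agree. All totals in $\mathbf w_1$ outside $\tilde W\cup J'$ will vanish. So the residual of $\tilde c_m$ at the end of $\mathbf w_1$ equals that of $c_m$ at the start of $\mathbf w_2$. Giving $\tilde W$ the same units $\lambda,\kappa$ as $W$, we may treat its final potentials as the initial potentials on $W$.

We now specify $\mathbf w_1$. Take an interval of $\delta$ spanning $\tilde W$ and the neighbours of the apex column $z'$. Obtain vacant strands on both sides by discarding registers at rows in $J'$, as in Step 3.

During $\mathbf w_1$, the residual of $z'$ is a fixed affine function of the potentials, and its coefficients sum to a unit. So if we copy a new register to all strands spanned by its neighbours, the letter $z'$ forces that register to take a value $g$, the same each time. Using this, let $\mathbf w_1$ do the following:

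1. Discard the holes of $\tilde W$ and push its other registers to its right end.
2. Create the supply and place it on strands corresponding to a prescribed subset of $W_0$.
3. Return all other registers to their places and overwrite all vacant strands.

Let $\mathbf w_2$ be the word of Step 3, except that $W$ starts already rearranged.

In any solution, the totals of $\tilde v_m$ and $v_m$ cancel whenever $m\in W$ is not a hole. Their contributions to $u\cdot x$, and to (2) at the start of $\mathbf w_2$, therefore cancel too. All other nonzero totals are at rows in $J$. As in Step 3, their sum is zero, and $u\cdot x=0$.

It remains to find a solution, for which we must allow for the dependence of $g$ on the totals. For $Z\in R^W$, prescribe total $\lambda_m(Z_m-\bar X_m)$ at $\tilde v_m$, its negative at $v_m$, and zero elsewhere. Then $\mathbf w_1$ starts with potentials $\bar X$ on $\tilde W$, and $\mathbf w_2$ starts with $Z$ on $W$ and $\bar X$ elsewhere. The ground value is an affine function $g(Z)$, and this function does not depend on where the supply is placed.

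We obtain a solution if $Z$ has the non-hole values of $\bar X$ at the right end of $W$, and has on the supply strands the values needed to run $\Pi$ on $\bar X$ with ground $g(Z)$. Its other coordinates are unrestricted.

For each factor of $R$ in which $g(Z)$ depends on some coordinate in $W_0$, reserve one such strand. Place the supply away from the reserved strands. In each such factor, prepare the supply for ground value $0$ and use the reserved coordinate to make $g(Z)=0$. In every other factor, $g(Z)$ is already determined, and we prepare the supply for that value. So there is a solution, contradicting tightness. ∎

## 7. The planar case

Exchanging rows with columns, and $b$ with $u$, preserves tightness and exchanges the two kinds of apex. By Proposition 12 we may assume that **no line has a fork or an apex row**.

**Lemma 13.** Each component of $\Gamma[K]$ is obtained from a two-way infinite path by replacing each vertex with a finite independent set, called a *class*, and joining consecutive classes completely. For rows $v$ in one class, the vectors $B(v,\cdot)|_K$ are proportional.

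*Proof.* Call a vertex off a line a *twin* if it has the same neighbours on the line as some vertex of the line. Substituting it for that vertex gives another line. We show that every $z\in K$ off a line, with a neighbour on it, is a twin. Note that a row off a line cannot have exactly one neighbour on it.

Let $z$ be a row with extreme neighbours $c_i,c_j$. If $j>i+1$, reroute the line through $z$. Then $v_{i+1}$ has exactly one neighbour on the new line. So $j=i+1$, and $z$ is a twin.

Let $z$ be a column with extreme neighbours $v_i,v_j$. If $j>i+1$, reroute through $z$. Then $v_{i+1}$ either has exactly one neighbour on the new line or forms a fork with $c_i$. So $z$ is a twin unless it has just one neighbour, say $v_0$.

In that case take a line $\gamma'$ through $z$, and let $v,v'$ be the neighbours of $z$ on $\gamma'$. Since there is no fork, $v$ is $v_0$ or a twin of some $v_j$. If $j\ne0$, substitute $v$ for $v_j$. Now $z$ has two neighbours on the line, so it is a twin and can be substituted too. This leaves $v_j$ with exactly one neighbour on the line, which is impossible.

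Hence $v$, and likewise $v'$, is adjacent to $c_0$. So $c_0$ is a twin of $z$ on $\gamma'$. After substituting $c_0$ for $z$, the row $v_1$ is a twin of $v$ or $v'$. As $v_1\not\sim z$, it has exactly one neighbour on $\gamma'$, a contradiction.

Define a class to be a vertex of a line together with its twins. Substituting any member of a class, and applying what we have proved, shows that its neighbours in $K$ are exactly the two adjacent classes. Proportionality follows because a twin row is not an apex row, whichever columns we substitute on its two sides. ∎

**Lemma 14.** The row classes can be partitioned into finitely many *tracks*. Each track is a clopen convex set of classes lying over one class in a chart, and inherits its order and directions of approach from that chart.

The tracks can be cut into finitely many convex *pieces* with the following property. On each piece there are two maps, which give the two classes at distance two from each class. Each map is a bijection onto a convex subset of a track. It either preserves both order and directions of approach, or reverses both.

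*Proof.* Fix a row class $C$, and take a chart for the nine classes within distance four of it. Since adjacency is closed, we may shrink the chart so that every point of $K$ over one of the middle seven classes has all its neighbours in $K$ inside the chart.

By Lemma 10, a subpath of a line in the chart projects to an induced path. If it has at least four vertices, the projection runs through consecutive classes without turning back. Every point of $K$ lies on a line. It follows that the same positions are occupied by $K$ over each of the middle five classes. Moreover, the points of $K$ at one position over one of these classes form exactly one class.

So the classes over $C$ form a linearly ordered clopen set $O_C$. Equality of position gives isomorphisms to the two ordered sets of classes at distance two. In all these ordered sets, compactness shows that the convex clopen neighbourhoods of a class form a neighbourhood basis.

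Two such ordered sets containing a class $D$ agree near $D$ up to reversal, including directions of approach. Indeed, near $D$ and an adjacent class, each chart or its reverse is a chart for those two classes. In any such chart, directions are determined by the original orders of the parts. The order of the classes is determined as follows. Let $v$ lie over $p\in D$, and let $c$, lying over $r$, be adjacent to another nearby class $D'$. Then $v$ precedes $D'$ exactly when $U(v,c)=U(p,r)$.

Cover the rows of $K$ by finitely many sets $O_C$, make them disjoint, and split them into convex clopen sets. These are the tracks. By the local agreement, every class has a neighbourhood that can serve as a piece. Compactness gives finitely many pieces. ∎

### The equations along a line

For a track over $C$, Lemma 13 lets us write $B(p,r)=\alpha_p\beta_r$, with units $\alpha_p,\beta_r$, for $p\in C$ and its neighbours $r\in K$. Let $D$ be a class in the track. For $v\in D$ over $p$, and a neighbour $c\in K$ over $r$, put $\alpha(v)=\alpha_p$ and $\beta(c,D)=\beta_r$. Then
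$$B(v,c)=\epsilon(D)\,\alpha(v)\,\beta(c,D),$$
where $\epsilon(D)$ is $1$ or $-1$ according as $D$ is approached from below or above.

Put $\chi^\pm(v,D)=1$ if $v$ precedes $D$ in the same track, or if $v\in D$ and $\epsilon(D)=\pm1$. Otherwise put $\chi^\pm(v,D)=0$. For rows $v$ and columns $c$ of $K$, define $\Phi$ by the first of the following identities. The second then follows.
$$\begin{aligned}
U(v,c)&=\Phi(v,c)+\sum_{D\sim c}\alpha(v)\beta(c,D)\chi^+(v,D),\\
U(c,v)&=\Phi(v,c)+\sum_{D\sim c}\alpha(v)\beta(c,D)\chi^-(v,D).
\end{aligned}\tag{3}$$

The function $\Phi$ is locally constant. The two classes adjacent to $c$ vary continuously with $c$, so a summand is locally constant unless $v\in D$. If $v\not\sim c$, then $U$ is locally constant by (a). If $v\in D\sim c$, then by Lemma 10(2) the summand for $D$ accounts exactly for the local variation of $U$.

By compactness, the rows of $K$ fall into finitely many *types* such that $\Phi(v,\cdot)$ and $u(v)$ depend only on the type of $v$.

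Fix a line, let $D_i$ be the class of $v_i$, and consider words on strands $1,\dots,n$. Let $x_i$ be the total of $v_i$, and let $t$ be the vector of sums of the $x_i$ over each type. Then $u\cdot x$ is a linear function of $t$. Put
$$Y_i^\pm=\sum_{j=1}^n\alpha(v_j)\,x_j\,\chi^\pm(v_j,D_i).$$
In some order, these are the partial sums along the track just before and just after $v_i$.

By (3), the initial ($-$) and final ($+$) residuals of $c_i$ are
$$\beta(c_i,D_i)Y_i^\pm+\beta(c_i,D_{i+1})Y_{i+1}^\pm+\ell_i(t),$$
with $\ell_i$ affine. The initial and final potentials can therefore be taken to be
$$X_i^\pm=\frac{\epsilon(D_i)}{\lambda_i\alpha(v_i)}\,Y_i^\pm+\sum_{j<i}\kappa_j\ell_j(t).\tag{4}$$

Arrange the $2n$ *ends* $(i,\pm)$ on a circle in the order
$$(1,-),\dots,(n,-),(n,+),\dots,(1,+).$$
When two of our rows are consecutive in a track, join their facing ends by a *chord*. These are the two ends carrying the same partial sum.

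Now regard the $X_e$, for ends $e$, and $t$ as unknowns. Define $Y$ by (4), and put $x_i=\lambda_i(X_i^+-X_i^-)$. These unknowns arise from totals exactly when:

1. $Y_e=Y_{e'}$ for every chord $ee'$;
2. $Y_e=0$ at the first end of each track;
3. each coordinate of $t$ is the sum of the $x_i$ of that type.

Call these equations $\Sigma_n$. The number of equations of the last two kinds, and the number of ends without a chord, are bounded independently of $n$.

Every noncrossing partition $\pi$ of the ends is implemented by a word whose runs demand exactly that $X$ be constant on each block. To see this, merge the initial registers of each block, innermost first, discarding a block if it has no final end. Then do the reverse for the final ends. This never needs more than $n$ registers.

Let $T_n(\pi)$ be the set of values of $t$ in solutions of $\Sigma_n$ that are constant on the blocks of $\pi$. The identity partition pairs $(i,-)$ with $(i,+)$ and forces $x=0$, so $T_n(\mathrm{id})=\{0\}$. Any other partition with $T_n(\pi)=\{0\}$ gives a nonempty word and hence a null set. It remains to find one.

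### Bands

Consider a chord between $(i,\sigma)$ and $(j,\tau)$. For all but boundedly many chords, $1<i,j<n$, the classes $D_i,D_j$ lie in one piece, and neither $D_0$ nor $D_{n+1}$ lies between them.

The two maps of Lemma 14 then send this pair to $(D_{i+1},D_{j+\eta})$ and $(D_{i-1},D_{j-\eta})$, for some $\eta=\pm1$. Each image pair is consecutive, since a class $D_l$ between its members would have a preimage $D_{l\pm1}$ between $D_i$ and $D_j$. The signs of the facing ends are unchanged, because order and direction are preserved or reversed together. So the neighbours of $(i,\sigma)$ on the circle are joined by chords to the neighbours of $(j,\tau)$.

It follows that the chords form boundedly many *bands*, each a monotone matching between two disjoint intervals of ends. Here an exceptional chord is a band by itself, and an interval matched to itself is cut in half.

Choose one side of each band. Its chord equations have the form $X_{e'}=\theta X_e+\mu(t)$, with $e$ on the chosen side and $\mu$ affine. Use them to eliminate the other side. The remaining equations become
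$$\sum_e\nu_eX_e=\nu(t),\tag{5}$$
summed over the chosen sides and the ends without chords. The vectors $\nu_e$ and the affine map $\nu$ range over finite sets independent of $n$.

Label each chord by its equation, its vector $\nu_e$, and the sum of these vectors over the earlier chords in its band. Each band is now a word over a fixed finite alphabet. For infinitely many $n$ the following data agree:

- the arrangement of band sides and unpaired ends, including the direction of each matching;
- the map $\nu$ and the coefficients of the unpaired ends;
- the sum of the $\nu_e$ over each band.

Higman's lemma says that words over a finite alphabet are well-quasi-ordered by the subsequence relation. Hence there are two such integers $n<n'$ for which every band of $\Sigma_n$ is a subsequence of the corresponding band of $\Sigma_{n'}$. This embeds the ends for $n$ among those for $n'$, preserving their order. Because partial sums and band sums agree, every maximal run of unused chords in a band has $\sum\nu_e=0$.

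Define a partition $\pi$ of the $2n'$ ends as follows. On the used ends, copy the identity partition for $n$. For each maximal unused run, make its chosen side one block and the ends on its other side singletons. This partition is noncrossing. It has singletons, so it is not the identity.

For an $X$ constant on these blocks, each unused run contributes zero to (5). Its chord equations merely determine the singleton variables. All remaining equations are those of $\Sigma_n$ with the identity partition. Therefore
$$T_{n'}(\pi)=T_n(\mathrm{id})=\{0\}.$$
This contradicts tightness and completes the proof of Theorem 5. ∎
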